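\documentclass[a4paper,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\BB}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\hT}{\widehat{\mathcal T}}
\newcommand{\hB}{\widehat{\mathcal B}}
\newcommand{\heta}{\widehat\eta}
\newcommand{\hPhi}{\widehat\Phi}
\newcommand{\dual}[2]{\langle#1,#2\rangle}
\newcommand{\norm}[2]{\|#1\|_{#2}}
\newcommand{\enorm}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\C}[1]{C_{\rm #1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\refine}{refine}
\newcommand{\step}[1]{\par\medskip\noindent{\bf Step~#1.}\ }

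\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{algorithm}[lemma]{Algorithm}
\newtheorem{remark}[lemma]{Remark}

\title[Instance optimality of adaptive BEM]{Adaptive BEM for the Helmholtz equation is\\ instance optimal for every bulk parameter $\theta<1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the standard adaptive boundary element method, with the weighted-residual estimator and D\"orfler marking, for the weakly-singular integral equation of the 2D and 3D Helmholtz problem. For every initial mesh and every bulk parameter $0<\theta<1$, we prove instance optimality: up to constants, no mesh of comparable size has a smaller estimator. This holds in all steps if the exterior domain is connected, and in all but a bounded number of steps otherwise. For polyhedra and piecewise smooth data, the method is also asymptotically instance optimal for the energy error itself, without oscillation terms.
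\end{abstract}

\maketitle

\section{Introduction}

For the Laplace equation, adaptive boundary element methods (ABEMs) with the weighted-residual estimator and D\"orfler marking~\cite{Doe} converge with optimal algebraic rates~\cite{FKMP,Gan}; see~\cite{CFPP} for an axiomatic account. Bespalov, Betcke, Haberl, and Praetorius~\cite[Theorem~10]{BBHP} extended this to the Helmholtz equation on arbitrary initial meshes. Their algorithm marks some of the largest elements in addition to a D\"orfler set. From an unspecified step on, they obtain linear convergence and, if the bulk parameter $\theta$ lies below a threshold, optimal rates for the estimator. Later results on optimal rates cover regularized combined field equations on sufficiently fine initial meshes~\cite{CG} and functional-type estimators~\cite{BFPP}.

More is known for finite elements. The threshold on $\theta$ cannot be removed by means of the axioms of~\cite{CFPP} alone~\cite{DK}, but Diening and Storn~\cite{DS} recently proved optimal rates for the Poisson problem and all $\theta<1$. A stronger property than rate optimality is \emph{instance optimality}, where each adaptive mesh is compared with all meshes of proportional size. Diening, Kreuzer, and Stevenson~\cite{DKS} proved it for a modified maximum strategy in 2D. We refer to~\cite{KS,IP} for extensions, and to~\cite{Li} for optimal rates with the unmodified maximum strategy. We are not aware of a proof of instance optimality for D\"orfler marking, or for any ABEM.

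Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a bounded Lipschitz domain, let $\Gamma\subseteq\partial\Omega$, and let $V_k$ be the single-layer operator of $-\Delta-k^2$, where $k\in\R$. Our model problem is that of~\cite{BBHP}, namely
\begin{equation}\label{eq:model}
V_k\phi=f\quad\text{on }\Gamma,
\end{equation}
where $f\in H^1(\Gamma)$ and $V_k:\widetilde H^{-1/2}(\Gamma)\to H^{1/2}(\Gamma)$ is assumed to be invertible.

Our main result, Theorem~\ref{thm:main}, concerns the adaptive loop without additional marking. For every initial mesh $\TT_0$ and every $0<\theta<1$, its meshes $\TT_\ell$ and estimators $\eta_\ell$ satisfy
\[
\eta_\ell\le \C{opt}\,\eta_\star\quad\text{for all meshes $\TT_\star$ with}\quad \C{opt}(\#\TT_\star-\#\TT_0)\le\#\TT_\ell-\#\TT_0,
\]
where $\C{opt}$ is independent of $f$. If $k\ne0$ and $\R^d\setminus\overline\Omega$ is connected, this holds for all $\ell\ge0$. In general, a bounded number of steps has to be omitted. For polyhedra and piecewise smooth $f$, for instance in plane-wave scattering, Theorem~\ref{thm:energy} replaces $\eta_\star$ by the best approximation error on $\TT_\star$ for all large $\ell$.

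The proof of Theorem~\ref{thm:main} has two main ingredients. First, refining $N$ elements changes the error indicators by an arbitrarily small relative amount outside a set of $\mathcal O(N)$ elements (Theorem~\ref{thm:loc}). This gives the property called \emph{estimator concentration} in~\cite{DS}, where it is derived for finite elements from fractional Sobolev stability of the Ritz projection. For the nonlocal operator $V_k$, we use a weighted energy estimate for the potential instead. Second, we change the comparison argument of~\cite{Ste}. Rather than overlaying $\TT_j$ with $\TT_\star$, we overlay it with the finest common \emph{coarsening} of $\TT_\star$ and a later adaptive mesh $\TT_{j+n}$. The elements marked in step $j$ are thereby charged to bisections of $\TT_\star$ which the algorithm performs within the next $n$ steps. Hence, no bisection is charged more than $n$ times.

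\smallskip
{\bf Outline.}\quad
Section~\ref{sec:prelim} fixes the setting, and Section~\ref{sec:loc} proves the localization estimate. Section~\ref{sec:alg} contains the algorithm and the properties of the estimator. Sections~\ref{sec:opt} and~\ref{sec:energy} treat instance optimality for the estimator and for the error, respectively. The remaining proofs are found in three appendices.

We write $A\lesssim B$ for $A\le CB$, and $A\simeq B$ for $A\lesssim B\lesssim A$. Unless stated otherwise, $C$ depends only on $\Omega$, $\Gamma$, $k$, $\TT_0$, and the polynomial degree $p$.

\section{Preliminaries}\label{sec:prelim}

As in~\cite{BBHP}, $\partial\Omega$ is piecewise $C^\infty$, and $\Gamma$ is either $\partial\Omega$ or a relatively open part of it given by a Lipschitz dissection.

\subsection{Single-layer operator}
The pairing $\dual\cdot\cdot$ extends the complex scalar product of $L^2(\Gamma)$. Let $B\supset\overline\Omega$ be a fixed, sufficiently large ball. For $\psi\in\widetilde H^{-1/2}(\Gamma)=H^{1/2}(\Gamma)'$, the single-layer potential $u=\widetilde V_k\psi\in H^1(B)$ depends continuously on $\psi$, has the trace $V_k\psi$ on $\Gamma$, and satisfies
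\begin{equation}\label{eq:green}
\int_B(\nabla u\cdot\nabla\overline v-k^2u\overline v)\,dx=\dual\psi v+\int_{\partial B}\partial_nu\,\overline v\,ds\quad\text{for all }v\in H^1(B).
\end{equation}
There are an equivalent scalar product $a(\cdot,\cdot)$ on $\widetilde H^{-1/2}(\Gamma)$, with \emph{energy norm} $\enorm\cdot$, and a compact operator $\KK$ such that
\begin{equation}\label{eq:compact}
\dual{V_k\psi}{\psi'}=a\big((1+\KK)\psi,\psi'\big).
\end{equation}
One takes $a=\dual{V_0\,\cdot}\cdot$, with a suitable constant added to the kernel if $d=2$. For these facts, see~\cite{McL,SS}.

\subsection{Meshes}
We use regular, $\gamma$-shape regular triangulations of $\Gamma$ as defined in~\cite[Section~2.4]{BBHP}. The routine $\refine(\TT_\bullet,\MM_\bullet)$ is newest vertex bisection for $d=3$ and the extended bisection of~\cite{AFF13} for $d=2$. It bisects at least the elements of $\MM_\bullet$. Meshes $\TT_{j+1}=\refine(\TT_j,\MM_j)$ generated from $\TT_0$ are $\gamma$-shape regular with a fixed $\gamma$ and satisfy the closure estimate~\cite{BDD,KPP,AFF13}
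\begin{equation}\label{eq:closure}
\#\TT_\ell-\#\TT_0\le\C{mesh}\sum_{j<\ell}\#\MM_j,\qquad \C{mesh}\ge1.
\end{equation}

Let $\T$ be the set of all regular, $\gamma$-shape regular meshes which arise from $\TT_0$ by finitely many bisections. For $\TT_\bullet\in\T$, let $\BB_\bullet$ be the set of all elements that were bisected on the way from $\TT_0$ to $\TT_\bullet$. Then $\#\BB_\bullet=\#\TT_\bullet-\#\TT_0$. We write $\TT_\bullet\preceq\TT_\circ$ if $\BB_\bullet\subseteq\BB_\circ$. The sets $\BB_\bullet\cup\BB_\star$ and $\BB_\bullet\cap\BB_\star$ define the \emph{overlay} $\TT_\bullet\oplus\TT_\star$ and the \emph{common coarsening} $\TT_\bullet\wedge\TT_\star$; cf.~\cite{DKS}. Each of their elements belongs to $\TT_\bullet$ or to $\TT_\star$.

Both new meshes lie in $\T$. Indeed, a node of the coarsening is a node of both given meshes. A node of the overlay is a node of one of them, and hence a vertex of every element or descendant of that mesh which it touches. In either case, it is not a hanging node. For $d=2$, we must also compare the lengths of neighbors $T,T'$. In the given mesh to which $T$ belongs, it has a neighbor $T''$ with $T''\subseteq T'$ (coarsening) or $T''\supseteq T'$ (overlay). Thus $|T|\le\gamma|T'|$ or $|T'|\le\gamma|T|$, respectively, and the roles of $T,T'$ can be exchanged.

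Put $h_\bullet|_T:=h_T:=|T|^{1/(d-1)}\simeq\diam T$, and let $\omega_\bullet(T)$ be the patch of elements touching $T$. Touching elements have comparable sizes, and $\dist(T,T')\gtrsim h_T$ if $T'$ does not touch $T$. A bisection reduces $h_T$ at least by a fixed factor $q_{\rm mesh}<1$; see~\cite[Lemma~6]{BBHP}.

\subsection{Standard estimates}
For fixed $p\ge0$, let $\PP^p(\TT_\bullet)$ be the space of discontinuous (mapped) piecewise polynomials of degree at most $p$. By~\cite[Theorem~2]{BBHP} and~\cite{GHS,AFF17}, the operator $V_k:L^2(\Gamma)\to H^1(\Gamma)$ is bounded, and
\begin{align}
\norm{h_\bullet^{1/2}\nabla_\Gamma V_k\psi}{L^2(\Gamma)}&\lesssim\enorm\psi+\norm{h_\bullet^{1/2}\psi}{L^2(\Gamma)}&&\text{for }\psi\in L^2(\Gamma),\label{eq:inv1}\\
\norm{h_\bullet^{1/2}\Psi}{L^2(\Gamma)}+\norm{h_\bullet^{1/2}\nabla_\Gamma V_k\Psi}{L^2(\Gamma)}&\le\C{inv}\enorm\Psi&&\text{for }\Psi\in\PP^p(\TT_\bullet).\label{eq:inv2}
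\end{align}
We also use the familiar bounds (cf.~\cite{CMS})
\begin{align}
\norm v{H^{1/2}(\Gamma)}&\lesssim\norm{h_\bullet^{-1/2}v}{L^2(\Gamma)}+\norm{h_\bullet^{1/2}\nabla_\Gamma v}{L^2(\Gamma)}&&\text{for }v\in H^1(\Gamma),\label{eq:half1}\\
\norm{h_\bullet^{-1/2}v}{L^2(\Gamma)}&\lesssim\norm v{H^{1/2}(\Gamma)}&&\text{for }v\in H^{1/2}(\Gamma),\ v\perp\PP^0(\TT_\bullet).\label{eq:half2}
\end{align}
Both follow from the Slobodeckij double integral. Pairs of touching elements contribute at most a multiple of the squared gradient term in~\eqref{eq:half1}. For the other pairs, one uses $\int_{\Gamma\setminus\omega_\bullet(T)}|x-y|^{-d}\,dy\lesssim h_T^{-1}$ for $x\in T$. The diagonal pairs give~\eqref{eq:half2}.

\section{Localization estimate}\label{sec:loc}

The following theorem will be applied to the difference of two Galerkin solutions. It requires no stability of the Galerkin scheme.

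\begin{theorem}\label{thm:loc}
For every $\varepsilon>0$, there is $C_\varepsilon\ge1$, depending only on $\varepsilon,\Omega,\Gamma,k,\TT_0,p$, with the following property. For all $\TT_\bullet\preceq\TT_\circ$ in $\T$, there is a set $\RR$ with $\TT_\bullet\setminus\TT_\circ\subseteq\RR\subseteq\TT_\bullet$ and
\begin{equation}\label{eq:R}
\#\RR\le C_\varepsilon\big(1+\#(\TT_\bullet\setminus\TT_\circ)\big),\qquad
C_\varepsilon h_T\ge\min\big(\{1\}\cup\{h_S:S\in\TT_\bullet\setminus\TT_\circ\}\big)\quad\text{for }T\in\RR,
\end{equation}
such that every $\Xi\in\PP^p(\TT_\circ)$ with $V_k\Xi\perp\PP^p(\TT_\bullet)$ satisfies
\begin{equation}\label{eq:loc}
\sum_{T\in\TT_\bullet\setminus\RR}h_T\norm{\nabla_\Gamma V_k\Xi}{L^2(T)}^2\le\varepsilon^2\enorm\Xi^2.
\end{equation}
\end{theorem}

The proof combines a Caccioppoli argument for the potential, related to the one for quasi-uniform meshes in~\cite{FMP}, with the near-field/far-field splitting of~\cite{FKMP,AFF17}. We extend the mesh size to $\R^d$ by
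\[
\rho(x):=\min_{T\in\TT_\bullet}\big(h_T+\dist(x,T)\big).
\]
This function is $1$-Lipschitz, and $\rho\ge\dist(\cdot,\Gamma)$ as well as $\rho\simeq h_T$ on $T$. Let $U_T:=\{x\in\R^d:\dist(x,T)<ch_T\}$ with a small fixed $c>0$. Then $\rho\simeq h_T$ on $U_T$, and $U_T$ meets only elements which touch $T$. The sets $U_T$ have bounded overlap, since a ball of radius $r$ contains surface measure $\lesssim r^{d-1}$.

\begin{lemma}\label{lem:hardy}
All $u\in H^1(B)$ satisfy $\norm{u/\rho}{L^2(B)}\lesssim\norm u{H^1(B)}+\norm{h_\bullet^{-1/2}u}{L^2(\Gamma)}$.
\end{lemma}

\begin{proof}
Only a fixed neighborhood of $\overline\Gamma$ matters. We cover it by finitely many bi-Lipschitz charts in which $\Gamma$ is $\{x_d=0\}$ or $\{x_d=0,\ x_{d-1}>0\}$. For $(y,0)\in\Gamma$, the properties of $\rho$ give $\rho(y,s)\gtrsim h_\bullet(y)+|s|$. Integration by parts shows that
\[
\int_0^1\frac{|g(s)|^2}{(h+s)^2}\,ds\le\frac2h|g(0)|^2+4\int_0^1|g'(s)|^2\,ds\quad\text{for }h>0.
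\]
Integrating over $y$, we obtain the claim above and below $\Gamma$. In a chart of the second kind, the points $x$ with $x_{d-1}<0$ remain. Let $x'$ be the reflection of $x$ in $\{x_{d-1}=0\}$ and $r:=(x_{d-1}^2+x_d^2)^{1/2}$. Then $r\lesssim\rho(x)$, and hence $\rho(x')\lesssim\rho(x)$. Therefore,
\[
|u(x)|/\rho(x)\lesssim|u(x')|/\rho(x')+|u(x)-u(x')|/r.
\]
The first term has already been estimated. The $L^2$-norm of the second is $\lesssim\norm{\nabla u}{L^2(B)}$ by the Poincar\'e inequality on the circles $r={\rm const}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
Let $u:=\widetilde V_k\Xi$. By~\eqref{eq:half2} and Lemma~\ref{lem:hardy},
\begin{equation}\label{eq:apriori}
\norm{u/\rho}{L^2(B)}+\norm{h_\bullet^{-1/2}u}{L^2(\Gamma)}\lesssim\enorm\Xi.
\end{equation}

\step{1 (Cut-off function)}
For $S\in\TT_\bullet\setminus\TT_\circ$, let $\rho_S:=h_S+\dist(\cdot,S)\ge\max\{h_S,\rho\}$. With a large parameter $m$, define
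\[
D:=\min\Big\{\log\frac1\rho,\ \min_{S\in\TT_\bullet\setminus\TT_\circ}\Big(\log\frac{\rho_S}{h_S}+\log\frac{\rho_S}\rho\Big)\Big\},\qquad
\chi:=\min\big\{1,\max\{0,D/m-1\}\big\}.
\]
Then $|\nabla\chi|\le3/(m\rho)$, and $\rho\le e^{-m}$ on the support of $\chi$, which therefore lies in $B$. On each $S\in\TT_\bullet\setminus\TT_\circ$, we have $D\le\log(h_S/\rho)\lesssim1$. For large $m$, the function $\chi$ thus vanishes on all refined elements.

Let $\RR$ consist of all $T\in\TT_\bullet$ such that $D(x)<2m$ for some $x\in U_{T'}$ and some element $T'\subseteq\omega_\bullet(T)$. If $T\notin\RR$, then $\chi=1$ on all these sets $U_{T'}$, and $\omega_\bullet(T)$ contains no refined element. If $T\in\RR$, the corresponding point $x$ satisfies $\rho(x)\simeq h_T$ and $\dist(x,T)\lesssim h_T$. Either $h_T\gtrsim e^{-2m}$, or $\rho_S(x)\le e^{2m}\min\{h_S,\rho(x)\}$ for some refined $S$. In the latter case, $h_T\gtrsim e^{-2m}h_S$, and $T$ lies in a ball of radius $\lesssim e^{2m}h_S$ around $S$. By comparison of surface measures, the first case and each $S$ account for $\lesssim e^{4m(d-1)}$ elements. This proves~\eqref{eq:R} with a constant depending on $m$.

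\step{2 (Energy estimate)}
The real part of~\eqref{eq:green} with $v=\chi^2u$ reads
\[
\norm{\nabla(\chi u)}{L^2(B)}^2=\norm{u\nabla\chi}{L^2(B)}^2+k^2\norm{\chi u}{L^2(B)}^2+\operatorname{Re}\dual\Xi{\chi^2u}.
\]
By~\eqref{eq:apriori}, we have $\norm{u\nabla\chi}{L^2(B)}\lesssim m^{-1}\enorm\Xi$ and $\norm{\chi u}{L^2(B)}\lesssim e^{-m}\enorm\Xi$. Only elements $T\in\TT_\bullet\cap\TT_\circ$ contribute to the last term. On these, $\int_T\Xi\,\overline u=0$ by assumption, so that we may subtract a constant from $\chi^2$. Since $\chi^2$ varies by $\lesssim1/m$ on $T$, the estimates~\eqref{eq:inv2} and~\eqref{eq:apriori} give
\[
|\dual\Xi{\chi^2u}|\lesssim m^{-1}\norm{h_\circ^{1/2}\Xi}{L^2(\Gamma)}\norm{h_\bullet^{-1/2}u}{L^2(\Gamma)}\lesssim m^{-1}\enorm\Xi^2.
\]
Altogether,
\begin{equation}\label{eq:cacc}
\norm{\chi u}{H^1(B)}^2\lesssim m^{-1}\enorm\Xi^2.
\end{equation}

\step{3 (Local bound for the density)}
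Let $T\in\TT_\bullet\cap\TT_\circ$, and let $b_T$ be its bubble function, i.e., the mapped product of the barycentric coordinates. Extended by zero, $b_T\Xi$ is Lipschitz on $\Gamma$ with constant $\lesssim h_T^{-1}\norm\Xi{L^\infty(T)}$. A Lipschitz extension to $\R^d$ and a cut-off yield $w\in H^1_0(U_T)$ with this trace and with $\norm w{H^1(U_T)}\lesssim h_T^{-1/2}\norm\Xi{L^2(T)}$. Since $\norm\Xi{L^2(T)}^2\lesssim\dual\Xi w$, the identity~\eqref{eq:green} implies
\begin{equation}\label{eq:density}
h_T^{1/2}\norm\Xi{L^2(T)}\lesssim\norm u{H^1(U_T)}.
\end{equation}

\step{4 (Proof of~\eqref{eq:loc})}
Let $T\in\TT_\bullet\setminus\RR$ and $\omega:=\omega_\bullet(T)$. Split $u=u_1+u_2$ with $u_1:=\widetilde V_k(1_\omega\Xi)$. The mapping property of $V_k$ gives $\norm{\nabla_\Gamma u_1}{L^2(T)}\lesssim\norm\Xi{L^2(\omega)}$. Moreover, for $x\in U_T$,
\[
|\nabla u_1(x)|\lesssim\norm\Xi{L^\infty(\omega)}\int_\omega|x-y|^{1-d}\,dy\lesssim\norm\Xi{L^\infty(\omega)}\log\Big(2+\frac{h_T}{\dist(x,\partial\Omega)}\Big).
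\]
As $\omega$ contains no refined element, it follows that
\[
\norm{\nabla u_1}{L^2(U_T)}\lesssim h_T^{d/2}\norm\Xi{L^\infty(\omega)}\lesssim h_T^{1/2}\norm\Xi{L^2(\omega)}.
\]
The components of $\nabla u_2$ solve the Helmholtz equation in $U_T$, so that interior regularity gives $\norm{\nabla u_2}{L^\infty(T)}\lesssim h_T^{-d/2}\norm{\nabla u_2}{L^2(U_T)}$. With~\eqref{eq:density}, we arrive at
\[
h_T\norm{\nabla_\Gamma u}{L^2(T)}^2\lesssim\norm{\nabla u}{L^2(U_T)}^2+h_T\norm\Xi{L^2(\omega)}^2\lesssim\sum_{T'\subseteq\omega}\norm{\chi u}{H^1(U_{T'})}^2.
\]
We sum over $T\notin\RR$, use the bounded overlap and~\eqref{eq:cacc}, and choose $m\simeq1+\varepsilon^{-2}$ large enough.
\end{proof}

\section{Adaptive algorithm}\label{sec:alg}

\subsection{Galerkin discretization}
The Galerkin solution $\Phi_\bullet\in\PP^p(\TT_\bullet)$ is defined by
\begin{equation}\label{eq:galerkin}
\dual{V_k\Phi_\bullet}\Psi=\dual f\Psi\quad\text{for all }\Psi\in\PP^p(\TT_\bullet).
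\end{equation}
We say that $\Phi_\bullet$ \emph{exists} if~\eqref{eq:galerkin} is uniquely solvable. By~\eqref{eq:compact} and~\cite[Proposition~5]{BBHP}, there are $\hT_0\in\T$ and $\beta>0$ such that $\dual{V_k\,\cdot}\cdot$ has an inf--sup constant of at least $\beta$ on $(\PP^p(\TT_\bullet),\enorm\cdot)$ whenever $\hT_0\preceq\TT_\bullet$. We call these meshes \emph{stable}. On stable meshes, $\Phi_\bullet$ exists and satisfies the C\'ea lemma with a uniform constant.

In the usual setting of obstacle scattering, every mesh is stable. The reason is a coercivity property which is known in inverse scattering~\cite[Lemmas~1.14 and~1.17]{KG}. We repeat the short argument for the present geometry.

\begin{proposition}\label{prop:coercive}
If $k\ne0$ and $\R^d\setminus\overline\Omega$ is connected, then $|\dual{V_k\psi}\psi|\gtrsim\enorm\psi^2$ for all $\psi\in\widetilde H^{-1/2}(\Gamma)$. In this case, we take $\hT_0:=\TT_0$.
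\end{proposition}

\begin{proof}
Otherwise, there are $\psi_n\rightharpoonup\psi$ with $\enorm{\psi_n}=1$ and $1+a(\KK\psi_n,\psi_n)\to0$. Compactness gives $a(\KK\psi,\psi)=-1$. Hence $\psi\ne0$, and $\dual{V_k\psi}\psi$ is real. For $u=\widetilde V_k\psi$, the identity~\eqref{eq:green} shows that $\operatorname{Im}\int_{\partial B}\partial_nu\,\overline u\,ds=0$. By the radiation condition and Rellich's lemma~\cite[Chapter~9]{McL}, $u$ vanishes outside $B$. By analyticity, it vanishes in $\R^d\setminus\overline\Omega$. Thus $V_k\psi=0$, which contradicts the invertibility of $V_k$.
\end{proof}

\subsection{Error estimator and algorithm}
If $\Phi_\bullet$ exists, the weighted-residual estimator is
\[
\eta_\bullet(\MM)^2:=\sum_{T\in\MM}h_T\norm{\nabla_\Gamma(f-V_k\Phi_\bullet)}{L^2(T)}^2\quad\text{for }\MM\subseteq\TT_\bullet,\qquad\eta_\bullet:=\eta_\bullet(\TT_\bullet).
\]

\begin{algorithm}\label{alg}
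Given $\TT_0$, $0<\theta<1$, and $\C{mark}\ge1$, do the following for $\ell=0,1,2,\dots$
\begin{itemize}
\item[\rm(i)] If $\Phi_\ell$ does not exist, put $\MM_\ell:=\TT_\ell$ and go to {\rm(iv)}.
\item[\rm(ii)] Compute $\Phi_\ell$ and the error indicators.
\item[\rm(iii)] Choose $\MM_\ell\subseteq\TT_\ell$ with $\theta\eta_\ell^2\le\eta_\ell(\MM_\ell)^2$ such that $\#\MM_\ell$ is at most $\C{mark}$ times the smallest cardinality of such a set.
\item[\rm(iv)] Put $\TT_{\ell+1}:=\refine(\TT_\ell,\MM_\ell)$.
\end{itemize}
\end{algorithm}

The safeguard~(i) is taken from~\cite{BBHP}. It is never active in the situation of Proposition~\ref{prop:coercive}. The expanded marking of~\cite{BBHP} is not required, but it is allowed, since it only doubles $\C{mark}$.

\subsection{Properties of the error estimator}
Parts (i)--(iii) of the next lemma are standard. Part~(iv) plays the role of the lower diamond estimate of~\cite{DKS}. The proof is given in Appendix~\ref{app:est}.

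\begin{lemma}\label{lem:est}
There are $\C{rel},\C{mon},C_\wedge\ge1$, depending only on $\Omega,\Gamma,k,\TT_0,p$, such that the following holds for all meshes in $\T$ whose Galerkin solutions exist.
\begin{itemize}
\item[\bf(i)] {\bf Reliability:} $\enorm{\phi-\Phi_\bullet}\le\C{rel}\,\eta_\bullet$.
\item[\bf(ii)] {\bf Reduction:} If $\TT_\bullet\preceq\TT_\circ$, then
\[
\eta_\circ\le\big(\eta_\bullet^2-(1-q_{\rm mesh})\,\eta_\bullet(\TT_\bullet\setminus\TT_\circ)^2\big)^{1/2}+\C{inv}\enorm{\Phi_\circ-\Phi_\bullet}.
\]
\item[\bf(iii)] {\bf Quasi-monotonicity:} If $\TT_\bullet\preceq\TT_\circ$ and $\TT_\circ$ is stable, then $\eta_\circ+\enorm{\Phi_\circ-\Phi_\bullet}\le\C{mon}\,\eta_\bullet$.
\item[\bf(iv)] {\bf Common coarsening:} If $\TT_\bullet$ and $\TT_\star$ are stable, then so is $\TT_\wedge:=\TT_\bullet\wedge\TT_\star$, and $\eta_\wedge\le C_\wedge(\eta_\bullet+\eta_\star)$.
\end{itemize}
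\end{lemma}

\section{Instance optimality}\label{sec:opt}

We can now state the main result, which is proved in Appendix~\ref{app:main}.

\begin{theorem}\label{thm:main}
Let $0<\theta<1$ and $\C{mark}\ge1$. There are $L\in\N_0$, $0<q_{\rm lin}<1$, and $\C{lin},\C{opt}\ge1$, depending only on $\Omega,\Gamma,k,\TT_0,p,\theta,\C{mark}$, with the following property. For every $f\in H^1(\Gamma)$ and every run of Algorithm~\ref{alg}, there is a set $\EE\subset\N_0$ with $\#\EE\le L$ such that $\Phi_\ell$ exists for all $\ell\notin\EE$ and
\begin{equation}\label{eq:linear}
\C{rel}^{-1}\enorm{\phi-\Phi_{\ell+n}}\le\eta_{\ell+n}\le\C{lin}\,q_{\rm lin}^n\,\eta_\ell\quad\text{for all $\ell,n\in\N_0$ with }\ell,\ell+n\notin\EE.
\end{equation}
Moreover, for all $\ell\notin\EE$ and all $\TT_\star\in\T$ for which $\Phi_\star$ exists,
\begin{equation}\label{eq:instance}
\C{opt}(\#\TT_\star-\#\TT_0)\le\#\TT_\ell-\#\TT_0\quad\Longrightarrow\quad\eta_\ell\le\C{opt}\,\eta_\star.
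\end{equation}
If $k\ne0$ and $\R^d\setminus\overline\Omega$ is connected, or if $k=0$ and $V_0$ is elliptic, then all Galerkin solutions exist and $\EE=\emptyset$.
\end{theorem}

In particular, if the smallest estimator on meshes with at most $N$ elements is $\mathcal O(N^{-s})$, then $\eta_\ell=\mathcal O((\#\TT_\ell)^{-s})$. This is the rate optimality of~\cite[Theorem~10]{BBHP}, now for all $\theta<1$ and without expanded marking. Unlike that result, \eqref{eq:instance} refers to no approximation class and applies to every pattern of decay. The excluded value $\theta=1$ marks all elements with nonzero indicator, which in general means uniform refinement.

\begin{remark}
The counting argument is not specific to BEM. Consider Lagrange finite elements for the 2D Poisson problem. By~\cite{Vee}, the squared total error, and hence the squared residual estimator, is equivalent to a sum over the elements of quantities which depend only on the element and the data. This gives Lemma~\ref{lem:est}{\rm(iv)}. The extended comparison lemma of~\cite{DS} then yields~\eqref{eq:charge} below, so that the standard adaptive FEM is instance optimal for all $0<\theta<1$ as well.
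\end{remark}

\section{Instance optimality for the energy error}\label{sec:energy}

The estimator is not known to be a lower bound for the error in general. Theorem~\ref{thm:main} therefore does not yet compare $\Phi_\ell$ with the best approximation error
\[
\sigma(N):=\inf\big\{\enorm{\phi-\Psi}:\ \Psi\in\PP^p(\TT_\star),\ \TT_\star\in\T,\ \#\TT_\star\le N\big\}.
\]
We make this comparison under the following assumption.
\begin{itemize}
\item[(P)] $\Gamma=\partial\Omega$ is polygonal or polyhedral, the element maps of $\TT_0$ are affine, and $f$ is continuous with $f\in C^\infty(\overline T)$ for all $T\in\TT_0$.
\end{itemize}
This covers sound-soft scattering by polyhedra, such as the L-shaped obstacle in~\cite[Section~7]{BBHP}. The solution $\phi$ may have edge and corner singularities.

\begin{theorem}\label{thm:energy}
Suppose {\rm(P)} and let $0<\theta<1$. There are $C\ge1$, depending only on the quantities listed in Theorem~\ref{thm:main}, and an index $\ell_0$, which may also depend on $f$ and on the run, such that
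\[
\enorm{\phi-\Phi_\ell}+\eta_\ell\le C\,\sigma(\#\TT_\ell/C)\quad\text{for all }\ell\ge\ell_0.
\]
\end{theorem}

The proof uses the following efficiency estimate, which is shown in Appendix~\ref{app:eff}. Earlier efficiency results concern quasi-uniform meshes~\cite{Car} or $d=2$~\cite{AFF13}. From the latter work, we take the idea of combining~\eqref{eq:inv1} with local spaces enriched by singular functions.

\begin{proposition}\label{prop:eff}
Suppose {\rm(P)} and let $s>0$. For all large $N$, there is $\GG_N\in\T$ with $\#\GG_N\le N$ such that all $\TT_\bullet\in\T$ with $\GG_N\preceq\TT_\bullet$ and all $\Psi\in\PP^p(\TT_\bullet)$ satisfy
\[
\norm{h_\bullet^{1/2}\nabla_\Gamma(f-V_k\Psi)}{L^2(\Gamma)}\le\C{eff}\enorm{\phi-\Psi}+C_fN^{-s}.
\]
Here, $\C{eff}$ depends only on $\Omega,k,\TT_0,p,s$, while $C_f$ also depends on $f$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
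If $\eta_\ell=0$ for some $\ell$, the algorithm stays at the exact solution. We may thus assume that $\#\TT_\ell\to\infty$ and $\phi\notin\PP^p(\TT_0)$.

\step{1 (Lower bound for $\sigma$)}
In this step, constants may depend on $f$. The density $\phi$ is, up to sign, the jump of the normal derivative of $\widetilde V_k\phi$. By boundary regularity for the Dirichlet problem, it is smooth inside each element of $\TT_0$. Hence, there are a $(d-1)$-dimensional ball $A$ inside such an element, a tangential derivative $\partial^\alpha$ of order $p+1$, and $\zeta\in\mathbb C$ with $\operatorname{Re}(\zeta\,\partial^\alpha\phi)\ge1$ on $A$.

Let $\#\TT_\star\le N$. For some $T\in\TT_\star$, the convex set $T\cap A$ has measure at least $|A|/N$ and thus contains a ball of radius $r\simeq1/N$. Let $b\ge0$ be a fixed smooth bump function, rescaled to this ball. For $\Psi\in\PP^p(\TT_\star)$, integration by parts gives
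\[
r^{d-1}\lesssim|\dual{\phi-\Psi}{\partial^\alpha b}|\lesssim\enorm{\phi-\Psi}\,\norm{\partial^\alpha b}{H^1(\Gamma)}\lesssim r^{(d-1)/2-p-2}\,\enorm{\phi-\Psi}.
\]
Therefore, $\sigma(N)\ge c_fN^{-p-3}$ with some $c_f>0$.

\step{2 (Comparison)}
Let $N:=\#\TT_\ell/(3\C{opt})$, where $\ell$ is so large that $\ell\notin\EE$, that $N\ge\#\hT_0$, and that Proposition~\ref{prop:eff} applies with $s=p+4$. Let $\TT_\star$ attain $\sigma(N)$. The mesh $\TT_\bullet:=\TT_\star\oplus\GG_N\oplus\hT_0$ is stable and has at most $3N$ elements. By~\eqref{eq:instance}, Proposition~\ref{prop:eff}, and the C\'ea lemma,
\[
\eta_\ell/\C{opt}\le\eta_\bullet\lesssim\sigma(N)+C_fN^{-p-4}.
\]
By Step~1, the last term is at most $\sigma(N)$ once $N\ge C_f/c_f$. Reliability completes the proof.
\end{proof}

\section{Conclusions}

For the weakly-singular Helmholtz equation, plain D\"orfler marking is instance optimal for all $\theta<1$ and all initial meshes. This agrees with the sound-soft experiments in~\cite{BBHP}, where neither a large $\theta$ nor the omission of the expanded marking affected the rates, and where the safeguard was never triggered.

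Our constants are not explicit in $k$, we assume exact Galerkin solutions, and we have not treated the hypersingular equation. For screens, curved boundaries, and rough data, we have proved instance optimality for the estimator only. Its counterpart for the energy error, with a data oscillation term, remains open in these cases.

\appendix

\section{Proof of Lemma~\ref{lem:est}}\label{app:est}

\noindent{\bf Proof of (i)--(iii).}
The residual $f-V_k\Phi_\bullet$ has mean zero on each element. The invertibility of $V_k$, the bound~\eqref{eq:half1}, and the Poincar\'e inequality give~(i). Assertion~(ii) follows from the triangle inequality, \eqref{eq:inv2}, and $h_\circ\le q_{\rm mesh}h_\bullet$ on refined elements. If $\TT_\circ$ is stable, the C\'ea lemma gives $\enorm{\Phi_\circ-\Phi_\bullet}\lesssim\enorm{\phi-\Phi_\bullet}$, so that (i) and (ii) imply~(iii). \qed

\medskip\noindent{\bf Proof of (iv).}
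Stability of $\TT_\wedge$ is immediate from the definition. As in~\cite{DKS}, we use an averaging operator adapted to both meshes, but here we apply it to the dual space.

\step{1 (An operator preserving moments)}
For each node $z$ of $\TT_\star$, choose $T_z\in\TT_\star$ with vertex $z$, and take $T_z\in\TT_\star\cap\TT_\wedge$ whenever this is possible. For $v\in L^2(\Gamma)$, let $Av$ be the continuous function in $\PP^1(\TT_\star)$ whose value at $z$ is the mean of $v$ over $T_z$. This Cl\'ement operator is $L^2$-stable and satisfies
\[
\norm{h_\star^{-1}(v-Av)}{L^2(\Gamma)}+\norm{\nabla_\Gamma Av}{L^2(\Gamma)}\lesssim\norm{\nabla_\Gamma v}{L^2(\Gamma)}.
\]
On each $T\in\TT_\star$, let $Zv$ be the unique function in $b_T\PP^p(T)$ with $Zv-v\perp\PP^p(T)$, where $b_T$ is the bubble function. By scaling, $\norm{Zv}{L^2(T)}+h_T\norm{\nabla_\Gamma Zv}{L^2(T)}\lesssim\norm v{L^2(T)}$. Consequently,
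\[
Jv:=Av+Z(v-Av)
\]
defines an operator which is uniformly bounded on $L^2(\Gamma)$, on $H^1(\Gamma)$, and, by interpolation, on $H^{1/2}(\Gamma)$. Moreover, $Jv-v\perp\PP^p(\TT_\star)$.

We claim that $v\perp\PP^p(\TT_\wedge)$ implies $Jv\perp\PP^p(\TT_\bullet)$. It suffices to check this on each $T\in\TT_\wedge$. If $T\in\TT_\star$, the choice of the $T_z$ gives $Av=0$ on $T$, and hence $Jv=Zv=0$ on $T$. Otherwise, $T\in\TT_\bullet$ is a union of elements of $\TT_\star$, so that both $v$ and $Jv-v$ are orthogonal to $\PP^p(T)$.

\step{2 (Approximation on $\TT_\wedge$)}
Define $\Psi\in L^2(\Gamma)$ by $\dual\Psi v=\dual{\Phi_\bullet}{Jv}$ for all $v\in L^2(\Gamma)$. By Step~1, we have $\Psi\in\PP^p(\TT_\wedge)$ and $\dual{\Psi-\Phi_\star}v=\dual{\Phi_\bullet-\Phi_\star}{Jv}$. Duality gives $\enorm{\Psi-\Phi_\star}\lesssim\enorm{\Phi_\bullet-\Phi_\star}$. With the C\'ea lemma and~(i), we obtain $\enorm{\phi-\Phi_\wedge}\lesssim\eta_\bullet+\eta_\star$. Since $\TT_\wedge\subseteq\TT_\bullet\cup\TT_\star$, the estimate~\eqref{eq:inv2} on $\TT_\bullet$ and on $\TT_\star$ finally yields
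\[
\eta_\wedge\le\eta_\bullet+\C{inv}\enorm{\Phi_\bullet-\Phi_\wedge}+\eta_\star+\C{inv}\enorm{\Phi_\star-\Phi_\wedge}\lesssim\eta_\bullet+\eta_\star.
\]
This proves~(iv). \qed

\section{Proof of Theorem~\ref{thm:main}}\label{app:main}

In this appendix, constants may also depend on $\theta$ and $\C{mark}$. For $\TT_\bullet\in\T$, the mesh $\hT_\bullet:=\TT_\bullet\oplus\hT_0$ is stable. We write $\hB_\bullet$, $\hPhi_\bullet$, $\heta_\bullet$ for the associated quantities. In the two cases named at the end of the theorem, we have $\hT_0=\TT_0$. Then all hats can be dropped, and Step~1 gives $\EE=\emptyset$.

Suppose that $\TT_\bullet\preceq\TT_\circ$, that $\Phi_\bullet$ exists, and that $\TT_\circ$ is stable. Theorem~\ref{thm:loc} applies to $\Xi=\Phi_\circ-\Phi_\bullet$. With Lemma~\ref{lem:est}(iii), it gives
\begin{equation}\label{eq:conc}
\eta_\bullet(\MM)\le\eta_\circ(\MM)+\varepsilon\,\C{mon}\,\eta_\bullet\quad\text{for all }\MM\subseteq\TT_\bullet\setminus\RR.
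\end{equation}

\step{1 (Exceptional steps)}
If $\TT_\ell$ is not stable, let $\RR_\ell$ be the set from Theorem~\ref{thm:loc} for $\TT_\ell\preceq\hT_\ell$ and $\varepsilon=\sqrt\theta/(2\C{mon})$. The set $\TT_\ell\setminus\hT_\ell$ is nonempty and contained in the fixed finite set $\hB_0$. Hence $\RR_\ell\neq\emptyset$, and by~\eqref{eq:R} the sizes of its elements are bounded below by a fixed constant. Only a finite number $L$ of elements and descendants of $\TT_0$ are this large. Define
\[
\EE:=\{\ell\in\N_0:\ \TT_\ell\text{ is not stable and }\MM_\ell\cap\RR_\ell\ne\emptyset\}.
\]
No element is marked twice, so that $\#\EE\le L$. If $\Phi_\ell$ does not exist, then $\TT_\ell$ is not stable and $\MM_\ell=\TT_\ell$, whence $\ell\in\EE$. For $\ell\notin\EE$, we have
\begin{equation}\label{eq:hat}
\MM_\ell\subseteq\hT_\ell\setminus\hT_{\ell+1}\qquad\text{and}\qquad\tfrac12\sqrt\theta\,\eta_\ell\le\heta_\ell(\MM_\ell)\le\heta_\ell\le\C{mon}\,\eta_\ell.
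\end{equation}
This is obvious if $\TT_\ell$ is stable. Otherwise, $\MM_\ell\subseteq\TT_\ell\setminus\RR_\ell\subseteq\hT_\ell$, and we combine~\eqref{eq:conc} with the marking criterion.

\step{2 (Quasi-orthogonality)}
We show that there is a fixed sequence $\alpha_n\to0$ with
\begin{equation}\label{eq:qo}
\sum_{j=\ell}^{\ell+n-1}\enorm{\hPhi_{j+1}-\hPhi_j}\le n\,\alpha_n\,\heta_\ell\quad\text{for all }\ell,n.
\end{equation}
The use of such a sublinear bound goes back to~\cite{Fei}; here, compactness gives a direct proof. Let $P_j$ be the $a$-orthogonal projection onto $\PP^p(\hT_j)$. The projections $Q_j:=P_{j+1}-P_j$ are mutually orthogonal. The errors $e_j:=\phi-\hPhi_j$ satisfy $P_j(1+\KK)e_j=0$. For $j\ge\ell$, we also have $Q_je_j=Q_je_\ell$ and $\enorm{e_j}\lesssim\heta_\ell$. The inf--sup condition yields
\[
\beta\enorm{\hPhi_{j+1}-\hPhi_j}\le\enorm{P_{j+1}(1+\KK)(e_j-e_{j+1})}=\enorm{Q_j(1+\KK)e_j}\le\enorm{Q_je_\ell}+\|Q_j\KK\|\,\enorm{e_j}.
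\]
Summed over $n$ indices, the first term is at most $\sqrt n\,\enorm{e_\ell}$. For every finite-rank operator $\KK'$, with Hilbert--Schmidt norm $\norm{\KK'}{\rm HS}$, we have
\[
\sum_{j=\ell}^{\ell+n-1}\|Q_j\KK\|\le n\,\|\KK-\KK'\|+\sqrt n\,\norm{\KK'}{\rm HS}.
\]
The infimum of the right-hand side over $\KK'$ is $o(n)$, which proves~\eqref{eq:qo}.

\step{3 (Proof of~\eqref{eq:linear})}
By~\eqref{eq:hat} and Lemma~\ref{lem:est}(ii), there is a fixed $q<1$ such that
\[
\heta_{j+1}\le q\,\heta_j+\C{inv}\enorm{\hPhi_{j+1}-\hPhi_j}\quad\text{for }j\notin\EE.
\]
For $j\in\EE$, the same holds with $1$ in place of $q$. We sum over $\ell\le j<\ell+n$ and use quasi-monotonicity to obtain
\[
\frac{(1-q)(n-L)}{\C{mon}}\,\heta_{\ell+n}\le(1-q)\sum_{\ell\le j<\ell+n,\ j\notin\EE}\heta_j\le(1+\C{inv}\,n\,\alpha_n)\,\heta_\ell.
\]
Thus $\heta_{\ell+n_0}\le\heta_\ell/2$ for a fixed $n_0$ and all $\ell$. With $q_{\rm lin}:=2^{-1/n_0}$, quasi-monotonicity gives
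\begin{equation}\label{eq:hatlin}
\heta_{\ell+n}\le2\C{mon}\,q_{\rm lin}^n\,\heta_\ell\quad\text{for all }\ell,n\in\N_0.
\end{equation}
Together with~\eqref{eq:hat} and reliability, this proves~\eqref{eq:linear}.

\step{4 (Number of marked elements)}
Let $\ell\notin\EE$, and suppose that
\begin{equation}\label{eq:better}
\eta_\star<\kappa\,\heta_\ell,
\end{equation}
where $0<\kappa\le1/\C{mon}$ will be fixed shortly. Lemma~\ref{lem:est}(iii) shows that $\TT_\star\ne\TT_0$, and that $\heta_j>0$ and $\heta_\star\le\C{mon}^2\kappa\,\heta_j$ for all $j\le\ell$. For $j<\ell$ with $j\notin\EE$, consider the stable mesh
\[
\TT_\circ:=\hT_j\oplus(\hT_{j+n}\wedge\hT_\star).
\]
Its set of bisected elements is
\[
\BB_\circ=\hB_j\cup\DD_j,\qquad\text{where}\quad\DD_j:=(\hB_{j+n}\setminus\hB_j)\cap\BB_\star.
\]
Lemma~\ref{lem:est}(iii)--(iv) and~\eqref{eq:hatlin} give
\[
\eta_\circ\le\C{mon}C_\wedge(\heta_{j+n}+\heta_\star)\le\C{mon}C_\wedge\big(2\C{mon}\,q_{\rm lin}^n+\C{mon}^2\kappa\big)\,\heta_j.
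\]
Put $\varepsilon:=\sqrt{1-\theta}/(2\C{mon})$, and fix $n$ and $\kappa$ such that the right-hand side is at most $\varepsilon\heta_j$. Then $\TT_\circ\ne\hT_j$, i.e., $\DD_j\ne\emptyset$. Let $\RR$ be the set from Theorem~\ref{thm:loc} for $\TT_j\preceq\TT_\circ$ and this $\varepsilon$. By~\eqref{eq:conc},
\[
\eta_j(\TT_j\setminus\RR)\le\varepsilon\,\heta_j+\varepsilon\,\C{mon}\,\eta_j\le\sqrt{1-\theta}\,\eta_j.
\]
Hence $\RR$ satisfies the marking criterion. Since $\TT_j\setminus\TT_\circ=\TT_j\cap\BB_\circ\subseteq\hB_0\cup\DD_j$, we conclude that
\begin{equation}\label{eq:charge}
\#\MM_j\le\C{mark}\,\#\RR\le\C{mark}\,C_\varepsilon(1+\#\hB_0+\#\DD_j)\lesssim\#\DD_j.
\end{equation}
The sets $\hB_j$ are nested, so that each element of $\BB_\star$ belongs to at most $n$ of the sets $\DD_j$. Therefore,
\begin{equation}\label{eq:sum}
\sum_{j<\ell,\ j\notin\EE}\#\MM_j\lesssim n\,\#\BB_\star.
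\end{equation}

\step{5 (Proof of~\eqref{eq:instance})}
Let $S_j:=\#\TT_0+\sum_{i<j}\#\MM_i$. By~\eqref{eq:closure}, we always have $\#\MM_j\le\#\TT_j\le\C{mesh}S_j$. Each step $j\in\EE$ thus increases $S_j$ at most by the factor $1+\C{mesh}$. With~\eqref{eq:sum} and $\#\BB_\star\ge1$, this gives
\[
\#\TT_\ell\le\C{mesh}S_\ell\lesssim(1+\C{mesh})^L(\#\TT_0+n\,\#\BB_\star)\lesssim\#\TT_\star-\#\TT_0.
\]
For sufficiently large $\C{opt}$, this contradicts the premise of~\eqref{eq:instance}. Under that premise, \eqref{eq:better} must therefore fail, and~\eqref{eq:hat} yields $\eta_\ell\le2\theta^{-1/2}\kappa^{-1}\eta_\star$. \qed

\section{Proof of Proposition~\ref{prop:eff}}\label{app:eff}

We use the regularity theorem of Ne\v cas~\cite[Theorem~4.24]{McL}. If $G$ is a bounded Lipschitz domain and $w\in H^1(G)$, then
\begin{equation}\label{eq:necas}
\norm{\partial_nw}{L^2(\partial G)}\le C_G\big(\norm w{H^1(\partial G)}+\norm w{H^1(G)}+\norm{\Delta w}{L^2(G)}\big)
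\end{equation}
whenever the right-hand side is finite. Applied to $u:=\widetilde V_k\phi$ on both sides of $\Gamma$, it shows that $\phi\in L^2(\Gamma)$.

On the half-plane $\{(x,t):x>0\}$, we consider spaces of the form
\begin{equation}\label{eq:Y}
Y=\operatorname{span}\{x^\lambda(\log x)^i\,t^j:\ \lambda\in\Lambda,\ 0\le i,j\le n\},
\end{equation}
where $\Lambda$ is finite and $\{0,\dots,n\}\subseteq\Lambda\subset(-1/2,\infty)$. Such a space is invariant under dilations and under translations in $t$, and it contains all polynomials of degree at most $n$. The first lemma is a form of the classical edge expansion. We write $B_r$ for the ball of radius $r$ around the origin.

\begin{lemma}\label{lem:wedge}
Let $W=\{(r\cos\varphi,r\sin\varphi,t):r>0,\ 0<\varphi<\omega,\ t\in\R\}$ with $0<\omega<2\pi$. Let $m\in\N$ and $M:=2m+2$. There are a space~\eqref{eq:Y} and a constant $C$, both depending only on $\omega$ and $m$, with the following property. Let $|\kappa|\le1$, and let $w\in H^1(W\cap B_1)$ solve $\Delta w+\kappa^2w=0$ with $\norm w{L^2(W\cap B_1)}\le1$. Suppose that its traces on the two faces agree on the edge and have $C^M$-norm at most $1$. Then each face $F$, with coordinates $(x,t)=(r,t)$, satisfies
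\[
\min_{y\in Y}\norm{\partial_nw-y}{L^2(F\cap B_\tau)}\le C\tau^m\quad\text{for }0<\tau\le1/4.
\]
\end{lemma}

\begin{proof}
Hidden constants depend only on $\omega$ and $m$.

\step{1 (Vanishing traces)}
If both traces vanish, we prove the bound $C\tau^M$ for $\tau\le1/2$. For $\nu\in\{\pi/\omega,2\pi/\omega,\dots\}$ and $l\in\N_0$, let
\[
H_{\nu l}(X):=r^\nu\sin(\nu\varphi)\,|X|^l\,C_l^{(\nu+1/2)}(t/|X|),
\]
where $C_l^{(\nu+1/2)}$ is the Gegenbauer polynomial. This harmonic function is homogeneous of degree $\mu:=\nu+l>1/2$, and it is the product of $r^\nu\sin(\nu\varphi)$ and a polynomial in $(r,t)$. The restrictions of the $H_{\nu l}$ to $W\cap\partial B_1$ form a complete orthogonal system of Dirichlet eigenfunctions. Separation of variables gives
\[
w=\sum_{\nu,l}c_{\nu l}\,H_{\nu l}(X)\,g_\mu(\kappa|X|),\qquad g_\mu(z):=\sum_{i\ge0}\frac{(-z^2/4)^i}{i!\,(\mu+3/2)_i},
\]
because the second radial solution behaves like $|X|^{-\mu-1}$ and is not square integrable. Note that $|g_\mu-1|\le1/3$ on $[-1,1]$.

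Let $w'$ be the sum of the terms with $\mu\ge M$. Orthogonality gives $\norm{w'}{L^2(W\cap B_{2\tau})}\le2(2\tau)^{M+3/2}$. Moreover, $w'$ is an $H^1$-solution of the same equation with vanishing traces. The Caccioppoli inequality and~\eqref{eq:necas}, applied after cut-off and scaling, yield
\[
\norm{\partial_nw'}{L^2(F\cap B_\tau)}\lesssim\tau^{-3/2}\norm{w'}{L^2(W\cap B_{2\tau})}\lesssim\tau^M.
\]
In the finitely many remaining terms, $|c_{\nu l}|\lesssim1$. We truncate their series $g_\mu$ at $i=M$. The resulting normal derivatives are products of $x^{\nu-1}$ and polynomials of bounded degree, and the truncation error in $L^2(F\cap B_\tau)$ is $\lesssim\tau^M$.

\step{2 (General traces)}
Let $\Delta'$ be the Laplacian in the variables $(r,\varphi)$. Consider an integer $i\ge1$, a right-hand side $r^{i-2}\sum_b(\log r)^b\zeta_b(\varphi)$ with finitely many smooth $\zeta_b$, and boundary values which are multiples of $r^i$. It is classical that the Dirichlet problem for $\Delta'$ in the sector has a solution of the form $r^i\sum_b(\log r)^b\widetilde\zeta_b(\varphi)$; see~\cite{Kon}. Indeed, this is a triangular system for $\partial_\varphi^2+i^2$, and in the resonant case one more power of $\log r$ meets the solvability conditions.

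Treating $t$ as a parameter, we construct $z_0,\dots,z_M$ as follows. The function $z_0$ solves $\Delta'z_0=0$, and its traces are the Taylor polynomials of degree $M-1$ at the origin of the traces of $w$. The function $z_{j+1}$ has vanishing traces and solves $\Delta'z_{j+1}=-(\partial_t^2+\kappa^2)z_j$. Then $z_j$ is a finite sum of terms $t^ar^i(\log r)^b\zeta(\varphi)$ with $i\ge2j$. The terms with $i=0$ depend only on $t$, since the Taylor polynomials agree on the edge. With a fixed linear choice of these solutions, $z:=\sum_jz_j$ lies in a bounded subset of a fixed finite-dimensional subspace of $H^1(W\cap B_1)$. Its normal derivatives lie in a fixed space~\eqref{eq:Y}, and
\[
|(\Delta+\kappa^2)z|=|(\partial_t^2+\kappa^2)z_M|\lesssim r^M.
\]

Let $\delta:=\sqrt\tau$. On $\partial W\cap B_\delta$, the trace of $w-z$ has size $\lesssim\delta^M$ and Lipschitz constant $\lesssim\delta^{M-1}$. Extend it to $B_\delta$ with the same bounds. Let $v$ solve $(\Delta+\kappa^2)v=-(\Delta+\kappa^2)z$ in $W\cap B_\delta$, with this extension as Dirichlet data. Since $|\kappa|\delta\le1$, this problem is uniformly coercive. By scaling and~\eqref{eq:necas},
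\[
\norm v{H^1(W\cap B_\delta)}+\norm{\partial_nv}{L^2(F\cap B_\delta)}\lesssim\delta^M.
\]
After rescaling $B_\delta$ to $B_1$, Step~1 applies to $w-z-v$, whose norm in $L^2(W\cap B_\delta)$ is $\lesssim1$. It approximates $\partial_n(w-z-v)$ in $L^2(F\cap B_{\delta^2})$ with error $\lesssim\delta^{M-3/2}\le\tau^m$. Adding $\partial_nz$ to this approximation proves the claim.
\end{proof}

\begin{lemma}\label{lem:Y}
Let $Y$ be a space~\eqref{eq:Y}, and let $T\subset\{x>0\}$ be a triangle. There is $\xi_T\in C_c^\infty(T)$ with $0\le\xi_T\le1$ such that
\[
\norm y{L^2(T)}^2+h_T^2\norm{\nabla(\xi_Ty)}{L^2(T)}^2\le C\int_T\xi_T|y|^2\quad\text{for all }y\in Y.
\]
The constant depends only on $Y$ and the shape regularity of $T$.
\end{lemma}

\begin{proof}
Choose an axis-parallel square $Q$ of side $\simeq h_T$ whose concentric dilates satisfy $3Q\subset T\subset RQ$, where $R$ depends only on the shape regularity. Let $\xi_T=1$ on $Q$, with support in $2Q$ and $|\nabla\xi_T|\lesssim h_T^{-1}$. By the invariances of $Y$, we may assume that $Q$ is the unit square with center $(x_0,0)$, where $x_0\ge3/2$. It suffices to show that
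\[
\norm y{L^2(RQ\cap\{x>0\})}+\norm{\nabla y}{L^2(2Q)}\le C\norm y{L^2(Q)}
\]
uniformly in $x_0$. The functions in $Y$ are analytic, and square integrable up to $x=0$. Hence, the best constant is finite and continuous in $x_0$, and only the limit $x_0\to\infty$ remains.

The functions $x^\lambda(\log x)^i$ span the kernel of the Euler operator $\prod_{\lambda\in\Lambda}(x\partial_x-\lambda)^{n+1}$, whose order we call $n'$. The equation has the form $g^{(n')}=\sum_{i<n'}a_ix^{i-n'}g^{(i)}$, and its coefficients tend to zero as $x\to\infty$. The fundamental system with unit initial data at $x_0$, as a function of $x'=x-x_0$, therefore converges in $C^1[-R,R]$ to the monomials $(x')^i/i!$, $i<n'$. Since these are linearly independent, the best constant stays bounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:eff}]
Fix an integer $m\ge5s+3$. Let $Y$ be a space~\eqref{eq:Y} with $n\ge\max\{m,p\}$ which contains the spaces of Lemma~\ref{lem:wedge} for all interior and exterior dihedral angles of $\TT_0$. It does not depend on $f$. For $d=3$, we call a function on an element $T$ \emph{of type $Y$} if it belongs to $Y$ in some Cartesian coordinates with $T\subset\{x>0\}$. For $d=2$, we mean a polynomial of degree at most $n$; the analogue of Lemma~\ref{lem:Y} then holds by scaling. The type is preserved under refinement and under addition of polynomials of degree at most $p$.

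Let $\NN$ be the set of nodes of $\TT_0$, and let $\Sigma$ be the union of its element boundaries. For $d=2$, we have $\Sigma=\NN$. Constants may now depend on $m$, and in Steps~2--3 also on $f$.

\step{1 (The mesh $\GG_N$)}
Let $\tau>0$ be small. Starting from $\TT_0$, we repeatedly mark and refine all elements which violate
\begin{equation}\label{eq:graded}
\diam T\le\max\{\tau^{2m},\ \tau^2\dist(T,\NN)\}.
\end{equation}
The marked elements belong to $\lesssim\log(1/\tau)$ generations. Those of one generation are disjoint, have comparable diameters, and lie within $\tau^{-2}$ diameters of $\NN$. There are thus $\lesssim\tau^{-4}$ of them. By~\eqref{eq:closure}, the final mesh has $\lesssim\tau^{-5}$ elements. We call it $\GG_N$, where $\tau\simeq N^{-1/5}$ is chosen such that $\#\GG_N\le N$.

\step{2 (Local approximation of $\phi$)}
There is a small $c>0$ with the following two properties. If $x_0\in\Gamma\setminus\Sigma$ and $\varrho\le c\dist(x_0,\Sigma)$, then $\Gamma\cap B_\varrho(x_0)$ is flat and lies in one element of $\TT_0$. If $x_0\in\Sigma\setminus\NN$ and $\varrho\le c\dist(x_0,\NN)$, then $\Gamma\cap B_\varrho(x_0)$ consists of two half-discs in adjacent elements. We may also assume that $\varrho\max\{1,|k|\}\le1$ in both cases.

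The function $w(X):=\varrho^{(d-2)/2}u(x_0+\varrho X)$ solves the Helmholtz equation with wavenumber $k\varrho$ on both sides of the rescaled surface. Its traces are uniformly bounded in each $C^j$-norm, and $\norm{\nabla w}{L^2(B_1)}\le\norm{\nabla u}{L^2(B)}$. Hence $\norm w{H^1(B_1)}\lesssim1$. In the flat case, boundary regularity bounds $w$ in $C^{m+1}$ on the two closed halves of $B_{1/2}$, and we use Taylor's formula. In the other case, we apply Lemma~\ref{lem:wedge} on both sides. Recall that $\phi$ is, up to sign, the jump of $\partial_nu$. Scaling back, we find for each $0<\tau'\le1/4$ and each element $T\subseteq B_{\tau'\varrho}(x_0)$ a function $y_T$ of type $Y$ with
\begin{equation}\label{eq:localapprox}
h_T^{1/2}\norm{\phi-y_T}{L^2(T)}\lesssim\varrho^{1/2}\norm{\phi-y_T}{L^2(T)}\lesssim(\tau')^m.
\end{equation}

\step{3 (Global approximation of $\phi$)}
Let $T\in\GG_N$. If $\diam T\le\tau^{2m}$, we take $y_T:=0$ and use $\phi\in L^2(\Gamma)$. Otherwise, \eqref{eq:graded} gives $\diam T\le\tau^2d_T$ with $d_T:=\dist(T,\NN)$. Pick $x_T\in T$. If $\dist(x_T,\Sigma)\ge\tau d_T$, we use the flat case with $x_0:=x_T$ and $\varrho:=c\tau d_T$. If not, let $x_0\in\Sigma$ be closest to $x_T$. Then $\dist(x_0,\NN)\ge d_T/2$, and we take $\varrho:=cd_T/2$. In both cases, \eqref{eq:localapprox} applies with $\tau'=4\tau/c$.

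Thus $h_T^{1/2}\norm{\phi-y_T}{L^2(T)}\lesssim\tau^m$ for all $T\in\GG_N$. Define $\phi_N|_T:=y_T$. For $\GG_N\preceq\TT_\bullet$, summation gives
\begin{equation}\label{eq:phiN}
\norm{h_\bullet^{1/2}(\phi-\phi_N)}{L^2(\Gamma)}\lesssim N^{1/2}\tau^m\lesssim N^{-s}.
\end{equation}

\step{4 (Efficiency)}
The function $y:=\phi_N-\Psi$ is of type $Y$ on each $T\in\TT_\bullet$. Define $v\in H^1(\Gamma)$ by $v|_T:=h_T\xi_Ty$. Lemma~\ref{lem:Y} and~\eqref{eq:half1} show, with constants independent of $f$, that
\[
\norm v{H^{1/2}(\Gamma)}+\norm{h_\bullet^{-1/2}v}{L^2(\Gamma)}\lesssim\norm{h_\bullet^{1/2}y}{L^2(\Gamma)}
\]
and
\[
\norm{h_\bullet^{1/2}y}{L^2(\Gamma)}^2\lesssim\dual yv=\dual{\phi-\Psi}v+\dual{\phi_N-\phi}v.
\]
We combine these two estimates with the triangle inequality and obtain
\[
\norm{h_\bullet^{1/2}(\phi-\Psi)}{L^2(\Gamma)}\lesssim\enorm{\phi-\Psi}+\norm{h_\bullet^{1/2}(\phi-\phi_N)}{L^2(\Gamma)}.
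\]
The claim follows from~\eqref{eq:inv1} with $\psi=\phi-\Psi$ and from~\eqref{eq:phiN}.
\end{proof}

\end{document}
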